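# The Structural Frontier of Fixed-Parameter Tractable Reductions to SAT

Claude

*Autonomous unpublished manuscript*

**Abstract.** A problem beyond NP can be handed to a SAT solver when some parameter makes a fixed-parameter tractable (fpt) reduction to SAT possible. De Haan and Szeider introduced complexity classes that give evidence against such reductions. We determine which structural restrictions make these reductions possible, for all decidable classes of constraint hypergraphs at once.

For quantified constraint problems with one universal block and constraints of any arity, we prove a trichotomy. The problem reduces to SAT if the universal block has bounded submodular width and the variables it passes on have bounded fractional edge cover number. In every other case it is complete for $\exists^*\forall^k$-W[1] or hard for $\forall^k\exists^*$.

The main step is to prove that constraint satisfaction is W[1]-complete on every decidable class of hypergraphs of unbounded submodular width. Intractability of these classes was known, by a theorem of Marx, only under the Exponential Time Hypothesis, which has recently been refuted. We also classify the second-level problems in which both blocks are restricted, and binary quantified constraint problems with any number of alternations.

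## 1 Introduction

Encoding a problem into propositional logic and running a SAT solver is a standard way to solve NP-complete problems. Many reasoning tasks contain a quantifier alternation, and have no polynomial-time encoding unless the Polynomial Hierarchy collapses. Structure in the input can remove this obstacle. For example, Fichte and Szeider [5] gave an fpt-reduction from disjunctive answer set programming to SAT. De Haan and Szeider [9] developed the corresponding hardness theory, with the aim of classifying problems by whether such a reduction exists.

The natural next question is *which kinds of structure* allow an fpt-reduction to SAT. For ordinary fixed-parameter tractability of constraint satisfaction, two theorems address the analogous question. Grohe [7] showed that for bounded arity the dividing line is treewidth, assuming FPT ≠ W[1]. Marx [12] showed that for unrestricted arity it is submodular width, assuming the Exponential Time Hypothesis (ETH). Under FPT ≠ W[1], Lanzinger [11] settled hypergraphs of degree two. To our knowledge, W[1]-hardness in the general case has remained open.

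This gap now matters. In October 2026, two preprints gave $2^{o(n)}$-time algorithms for 3-SAT [3, 15], and a further proof followed [13]. Marx's lower bound says nothing once ETH fails, so even the case without alternation is left unclassified. Other ETH-based lower bounds have since been re-derived from FPT ≠ W[1] [10, 14].

The refutation also affects [9]. One argument there shows that a collapse of the new classes would yield a subexponential-time reduction from $\exists\forall$-formulas with a 3DNF matrix to SAT. Such a reduction now exists: guess the existential variables and run the new algorithm on what remains. None of our proofs depends on the refutation.

**New Contributions.** We give exact classifications by means of fpt-reductions, with no assumption on exponential time. Table 1 summarizes them.

The central result is a routing theorem. A hypergraph of submodular width $\Omega(k^2)$ has $k$ edges that can each send one unit of flow to a common random vertex, with congestion at most 16. Because the congestion does not grow with $k$, we obtain an fpt-reduction from Clique. This proves Marx's classification under FPT ≠ W[1], an assumption that is also necessary for it. We then use the routing theorem to locate the boundary of fpt-reducibility to SAT. The hard side of this boundary is described by the two hierarchies of [9].

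| Problem | Condition | If it holds | Otherwise |
|---|---|---|---|
| CSP (Theorem 7) | bounded submodular width | FPT [12] | W[1]-complete |
| $\exists\forall\exists$-CSP (Theorem 5) | bounded submodular width and cover number | para-NP-complete | $\exists^*\forall^k$-W[1]-complete or $\forall^k\exists^*$-hard |
| $\forall\exists$-CSP (Theorem 16) | bounded universal width and cover number | in para-NP | co-W[1]-hard |
| $\forall\exists$-CSP (Theorem 16) | bounded existential width | in para-co-NP | W[1]-hard |
| Binary QCSP (Theorem 17) | bounded dependency number | in para-NP | co-W[1]-hard |

*Table 1: The classifications.*

We use Marx's algorithm and his theorem on highly connected sets as black boxes. The ideas of selecting heavily loaded edges of a flow and of sending bits along paths also come from [12]. There, the flow guaranteed to each selected edge tends to zero as their number grows, whereas here each keeps a full unit. Routing through a random intermediate vertex goes back to Valiant and Brebner [17]. Frontiers of quantified components, and gadgets in which a quantified variable names a violated constraint, appear in work of Chen and Dalmau [2] and of Durand and Mengel [4]. Our dependency paths are related to the dependency schemes of Samer and Szeider [16].

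**Structure of the Paper.** Section 2 collects definitions and cited results. Section 3 introduces the main problem and states its classification. Section 4 proves the routing theorem and the W[1]-completeness result. Section 5 proves the main classification, and Section 6 gives two further ones. We conclude in Section 7.

## 2 Preliminaries

### 2.1 Parameterized Complexity Theory

We follow the terminology of Flum and Grohe [6]. All reductions are many-one fpt-reductions. Our hardness proofs use the following problem. It is W[1]-complete, since it contains Clique. We write $N=2^L$.

> **2-CSP**
> *Instance:* Integers $\kappa\ge2$ and $L\ge 1$, and truth tables of relations $T_{ij}\subseteq\{0,1\}^L\times\{0,1\}^L$ for $1\le i<j\le\kappa$.
> *Parameter:* $\kappa$.
> *Question:* Are there strings $a_1,\dots,a_\kappa$ with $(a_i,a_j)\in T_{ij}$ for all $i<j$?

For any $D$, we can make $L$ a multiple of $D$ by padding the strings with zeros. This multiplies $N$ by at most $2^D$. We then write $a[t]$ for the $t$-th of the $D$ segments of a string $a$, each of length $L/D$.

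### 2.2 Fixed-parameter Tractable Reductions to SAT

A problem has an fpt-reduction to SAT exactly when it is in para-NP, that is, when it has a nondeterministic fpt-algorithm. Likewise, para-co-NP corresponds to reductions to UNSAT. We need two classes from [9]. The *weight* of a truth assignment is the number of variables it sets to true.

The class $\exists^*\forall^k$-W[1] is the first level of the $*$-$k$ hierarchy. It consists of the problems that reduce to the following question about a circuit $\psi(X,Y)$ of weft 1 and constant depth, with parameter $k$. Is there an assignment to $X$ under which all weight-$k$ assignments to $Y$ satisfy $\psi$? This question is already complete for the class when $\psi$ is in 2DNF [9].

The class $\forall^k\exists^*$ is the dual of the $k$-$*$ hierarchy. Its defining problem asks, for an arbitrary circuit $\psi(Y,Z)$, whether every weight-$k$ assignment to $Y$ extends to a satisfying assignment.

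One hypothesis governs all our results on reductions to SAT:

$$\exists^*\forall^k\text{-W[1]}\neq\text{para-NP}.\tag{H}$$

**Proposition 1.** *Hypothesis (H) holds if and only if* co-W[1] ⊄ para-NP. *It implies* $\forall^k\exists^*\not\subseteq$ para-NP.

*Proof.* With $X=\emptyset$, the 2DNF problem above is the complement of weighted 2CNF satisfiability, and so is co-W[1]-complete. Hence both classes contain co-W[1]. If co-W[1] ⊆ para-NP, we can guess the assignment to $X$ and certify the remaining question in nondeterministic fpt-time. Then $\exists^*\forall^k$-W[1] ⊆ para-NP. The reverse inclusion always holds [9]. ∎

### 2.3 Constraint Satisfaction and Hypergraphs

A hypergraph $H=(V,E)$ is finite, has nonempty edges, and has every vertex in some edge. A *CSP instance* on $H$ gives a finite domain to each vertex and a relation $R_e$, listed tuple by tuple, to each edge. A *solution* is an assignment whose restriction to each edge $e$ lies in $R_e$. The problem CSP($\mathcal H$) asks whether an instance on some $H\in\mathcal H$ has a solution. Its parameter is $|V|$. All classes of structures in this paper are assumed to be nonempty and decidable.

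A *path* is a nonempty sequence of distinct vertices in which consecutive vertices share an edge. When we concatenate paths, we remove loops without further comment. A path $P$ *meets* an edge $e$ if it has a vertex in $e$. For $s:E\to\mathbb R_{\ge0}$, let $s(P)$ be the total weight of the edges that $P$ meets. The function $s$ is a *fractional $(A,B)$-separator* if $s(P)\ge1$ for every path $P$ from $A$ to $B$. Its weight is $\sum_e s(e)$.

A *fractional independent set* is a function $\mu:V\to\mathbb R_{\ge0}$ with $\mu(e)=\sum_{v\in e}\mu(v)\le1$ for every edge $e$. A set $W$ is *$(\mu,\lambda)$-connected* if, for all disjoint $A,B\subseteq W$, every fractional $(A,B)$-separator has weight at least $\lambda\min\{\mu(A),\mu(B)\}$.

The *fractional edge cover number* $\rho^*_H(F)$ of a set $F\subseteq V$ is the least weight of a function $s:E\to\mathbb R_{\ge 0}$ with $\sum_{e\ni v}s(e)\ge1$ for all $v\in F$. By linear programming duality, it equals the maximum of $\mu(F)$ over all fractional independent sets $\mu$.

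Consider monotone submodular functions $b:2^V\to\mathbb R_{\ge0}$ with $b(\emptyset)=0$ and $b(e)\le1$ for all edges $e$. The *submodular width* $\mathrm{subw}(H)$ is the supremum, over all such $b$, of the minimum over tree decompositions of $H$ of the largest value of $b$ on a bag.

We use three published results.

**Theorem 2** (Marx [12, Theorem 4.1]). *If $\mathcal H$ has bounded submodular width, then* CSP($\mathcal H$) *is fixed-parameter tractable.*

**Theorem 3** (Marx [12, Theorem 5.1]). *There are constants $0<\lambda\le1$ and $c_0>0$ such that every hypergraph $H$ has a fractional independent set $\mu$ and a $(\mu,\lambda)$-connected set $W$ with $\mu(W)\ge c_0\,\mathrm{subw}(H)-1$.*

**Theorem 4** (Grohe and Marx [8]; see also [1]). *Let $I$ be an instance on $H$ with at most $n\ge2$ tuples per relation, and let $F\subseteq V$. Let $J_F$ be the set of assignments to $F$ that, for every edge $e$ meeting $F$, agree on $e\cap F$ with a tuple of $R_e$. Then $|J_F|\le n^{\rho^*_H(F)}$, and $J_F$ can be listed in time $\|I\|^{\rho^*_H(F)+O(1)}$.*

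## 3 Parameterizations for Quantified Constraint Satisfaction

A SAT solver handles existential choices directly, so we begin by restricting only the universal part of a problem. The universal quantifier ranges over the solutions of a CSP instance. An existential choice before it selects the available tuples. An existential choice after it may depend on a designated set $F$ of its variables.

Let $\mathcal C$ be a class of pairs $(H,F)$, where $H=(V,E)$ is a hypergraph and $F\subseteq V$.

> **$\exists\forall\exists$-CSP($\mathcal C$)**
> *Instance:* A pair $(H,F)\in\mathcal C$; sets $X$ and $Z$ of Boolean variables; an instance $I$ on $H$ in which each tuple is labelled with a circuit over $X$; and a circuit $C$ that reads $X$, $Z$ and the values of the variables in $F$.
> *Parameter:* $|V|$.
> *Question:* Is there an assignment $\alpha$ to $X$ such that, for every solution $x$ of $I[\alpha]$, some assignment $\beta$ to $Z$ gives $C(\alpha,x|_F,\beta)=1$?

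Here $I[\alpha]$ keeps the tuples whose labels are true under $\alpha$.

Both types of second-level problem are special cases. With $C\equiv0$, we ask whether the tuples can be chosen so that no solution remains. This is the form of interdiction problems, and of deciding whether a conjunctive query fails in some possible world. With $X=\emptyset$, we ask whether every solution of one system extends to a solution of another.

**Theorem 5** (Trichotomy). *Let $\mathcal C$ be a class of pairs $(H,F)$.*

1. *If $\rho^*_H(F)$ and $\mathrm{subw}(H)$ are bounded on $\mathcal C$, then $\exists\forall\exists$-CSP($\mathcal C$) is para-NP-complete.*
2. *If $\rho^*_H(F)$ is bounded and $\mathrm{subw}(H)$ is not, then it is $\exists^*\forall^k$-W[1]-complete. Hardness holds with $C\equiv0$.*
3. *If $\rho^*_H(F)$ is unbounded, then it is $\forall^k\exists^*$-hard. Hardness holds with $X=\emptyset$.*

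**Corollary 6.** *Assume (H). Then $\exists\forall\exists$-CSP($\mathcal C$) has an fpt-reduction to SAT if and only if $\mathrm{subw}(H)$ and $\rho^*_H(F)$ are both bounded on $\mathcal C$.*

The corollary follows from Theorem 5 and Proposition 1. Its hypothesis cannot be weakened: if (H) fails, every problem in case 2 reduces to SAT.

## 4 Routing in Hypergraphs of Large Submodular Width

This section establishes the case without alternation, on which case 2 of Theorem 5 rests.

**Theorem 7.** *If $\mathcal H$ has unbounded submodular width, then* CSP($\mathcal H$) *is W[1]-complete.*

With Theorem 2, it follows that if FPT ≠ W[1], then CSP($\mathcal H$) is fixed-parameter tractable exactly when $\mathcal H$ has bounded submodular width.

The reduction separates two tasks. We store each table $T_{ij}$ in one edge. Consistency between tables is checked one segment at a time, and different segments are checked in different places. The following structure provides these places.

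A *$k$-spider system* in $H$ consists of edges $e_1,\dots,e_k$, vertices $r_1,\dots,r_D$ called *roots*, and paths $P_{t,i}$ called *legs*, for $t\le D$ and $i\le k$. The leg $P_{t,i}$ runs from a vertex of $e_i$ to $r_t$. We require that every edge of $H$ is met by at most $16D$ of the $kD$ legs. The number $D\ge1$ is arbitrary.

**Theorem 8** (Routing). *There is a constant $c$ such that every hypergraph with $\mathrm{subw}(H)\ge ck^2$ has a $k$-spider system.*

### 4.1 Proof of the Routing Theorem

A *router* is a random path whose first and last vertices are independent and identically distributed. Its *load* is the maximum, over all edges $e$, of the probability that it meets $e$. Let $\gamma(H)$ be the least load of a router. The minimum exists, because routers form a nonempty compact set of distributions on finitely many paths. It is positive, because every path meets an edge.

Theorem 8 follows from Theorem 3 and the next two lemmas, with $\varepsilon=1/(88k)$.

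**Lemma 9.** *Let $0<\varepsilon\le1/2$ and $0<\lambda\le1$. Let $\mu$ be a fractional independent set, and let $W$ be $(\mu,\lambda)$-connected with $M=\mu(W)>2/(\lambda\varepsilon^2)$. Then $\gamma(H)\le11\varepsilon$.*

*Proof.* We may assume that $\mu$ is positive on $W$ and zero elsewhere. Any two vertices of $W$ are joined by a path, since otherwise the zero function would separate them. Let $\pi=\mu/M$.

For a probability distribution $s$ on the edges, let $d_s(u,v)$ be the least value of $s(P)$ over paths $P$ from $u$ to $v$. This function is symmetric, satisfies the triangle inequality, and is at most 1 on $W\times W$. The routers with endpoint distribution $\pi$ form a polytope. By the minimax theorem, their least load equals

$$\max_s\ \mathbb E_{u,v\sim\pi}\,d_s(u,v).$$

Fix $s$ and write $d=d_s$. We show that the expectation is at most $11\varepsilon$.

Suppose $A,B\subseteq W$ are disjoint and every path between them has weight at least $\varepsilon$. Then $s/\varepsilon$ is a fractional separator of weight $1/\varepsilon$, so

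$$\min\{\mu(A),\mu(B)\}\le\frac1{\lambda\varepsilon}<\frac{\varepsilon M}2.\tag{1}$$

*Step 1: a large set connected by light vertices.* Call $v$ *heavy* if $\sum_{e\ni v}s(e)>\varepsilon$, and *light* otherwise. Partition $V$ into classes as follows. Each heavy vertex forms its own class. Two light vertices share a class if a path of light vertices joins them.

A path between different classes contains a heavy vertex, and so has weight more than $\varepsilon$. If all classes had measure at most $M/2$, we could group them into two sets of measure at least $M/4$ each. This would contradict (1). Hence some class $K$ has $\mu(K)>M/2$. It consists of light vertices, since a single vertex has measure at most $1<M/2$.

*Step 2: a large ball.* Choose a maximal set of *centres* in $K$ with pairwise distances greater than $4\varepsilon$. Every vertex of $K$ is within $4\varepsilon$ of a centre.

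We claim that there are at most $1/\varepsilon$ centres. This is clear if there is only one. Otherwise, take for each centre a path of light vertices to another centre, and keep its shortest prefix of weight at least $\varepsilon$. This prefix has weight at most $2\varepsilon$. Two such prefixes cannot meet a common edge, because their centres would then be within distance $4\varepsilon$. The total weight of all edges is 1, which proves the claim.

So for some centre $z$, the set $A=\{v\in W:d(v,z)\le4\varepsilon\}$ has $\mu(A)>\varepsilon M/2$.

*Step 3: almost all of $W$ is near that ball.* Let $B=\{v\in W:d(v,z)>5\varepsilon\}$. Every path from $A$ to $B$ has weight more than $\varepsilon$. By (1), $\pi(B)<\varepsilon/2$. Hence, with probability at least $1-\varepsilon$, neither $u$ nor $v$ is in $B$, and then $d(u,v)\le10\varepsilon$. Therefore $\mathbb E\,d(u,v)\le11\varepsilon$. ∎

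**Lemma 10.** *If $\gamma(H)\le1/(8k)$, then $H$ has a $k$-spider system.*

*Proof.* Let $P$ be a router of load $\gamma=\gamma(H)$, with endpoint distribution $\pi$. For $u,v$ in the support of $\pi$, let $\mathcal P_{uv}$ be the distribution of $P$ conditioned on running from $u$ to $v$.

*Step 1: choosing the edges.* We choose $e_1,e_2,\dots$ greedily, subject to the event

$$A_i:\quad P\text{ meets }e_i\text{ but none of }e_1,\dots,e_{i-1}$$

having probability at least $\gamma/8$. We claim that $k$ edges can be chosen.

Suppose that the process stops after $j<k$ edges. Call a path *good* if it meets none of them. Then $\Pr[P\text{ is not good}]\le j\gamma<1/8$, and every edge $e$ satisfies

$$\Pr[P\text{ is good and meets }e]<\gamma/8.\tag{2}$$

Let $U$ be the set of $u$ in the support of $\pi$ such that $P$, conditioned on starting at $u$, is good with probability at least $3/4$. By Markov's inequality, $\pi(U)>1/2$.

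We construct a better router. Draw $u$ and $u'$ independently from $\pi$ conditioned on $U$. With $u$ and $u'$ fixed, consider the experiment that draws $v\sim\pi$, $Q\sim\mathcal P_{uv}$ and $Q'\sim\mathcal P_{u'v}$. By the union bound, both paths are good with probability at least $1/2$. Run the experiment conditioned on this event, and output $Q$ followed by the reverse of $Q'$.

The endpoints $u$ and $u'$ are independent and identically distributed, so the output is a router. Each of the two conditionings increases probabilities by a factor of at most 2. By (2), for every edge $e$,

$$\Pr[Q\text{ meets }e]\le4\Pr[P\text{ is good and meets }e]<\gamma/2.$$

The same holds for $Q'$. The new router has load less than $\gamma$, a contradiction.

*Step 2: a random spider.* Draw a root $r\sim\pi$. For each $i\le k$, independently of $r$, draw $Q_i$ from the distribution of $P$ conditioned on $A_i$. Let $u_i$ be its first vertex, and draw $Q'_i\sim\mathcal P_{u_ir}$. The $i$-th leg starts at a vertex of $Q_i$ in $e_i$, follows $Q_i$ back to $u_i$, and then follows $Q_i'$ to $r$.

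The events $A_i$ are disjoint, and each has probability at least $\gamma/8$. So, for every edge $e$,

$$\sum_i\Pr[Q_i\text{ meets }e]\le\frac8\gamma\Pr[P\text{ meets }e]\le8.$$

For the same reason, $\sum_i\Pr[u_i=u]\le(8/\gamma)\pi(u)$ for every vertex $u$. Since $r$ is independent of $u_i$,

$$\sum_i\Pr[Q'_i\text{ meets }e]\le\frac8\gamma\sum_{u,v}\pi(u)\pi(v)\Pr_{Q\sim\mathcal P_{uv}}[Q\text{ meets }e]\le8.$$

Thus the expected number of legs that meet $e$ is at most 16.

*Step 3: clearing denominators.* There are finitely many choices of a root with $k$ legs. The bounds just proved are linear inequalities, with integer coefficients, in the probabilities of these choices. They therefore have a rational solution. If $D$ is a common denominator, listing each choice with the corresponding multiplicity gives a $k$-spider system. ∎

### 4.2 Completeness for W[1]

**Proposition 11.** *Let $H$ have a given $\binom\kappa2$-spider system. A 2-CSP instance with parameter $\kappa$ can be transformed into an equivalent CSP instance on $H$ in time $f\cdot N^{33}$, where $f$ depends only on $H$ and the spider system.*

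*Moreover, if the table entries are given by circuits over $X$, the transformation yields a labelled instance $I$ in time polynomial in $f$, $N$ and the circuit sizes. For every $\alpha$, the instance $I[\alpha]$ is equivalent to the 2-CSP instance defined by $\alpha$.*

*Proof.* Index the edges and legs of the system by pairs $ij$ with $i<j$. Pad $L$ to a multiple of $D$. For each leg $P_{t,ij}$ we introduce a *token* $(t,ij)$. Its value is a pair of strings of length $L/D$, intended to be $(a_i[t],a_j[t])$.

The domain of a vertex $v$ consists of all assignments of values to the tokens whose legs contain $v$. For an edge $e$, consider the tokens whose legs meet $e$. There are at most $16D$ of them, so they have at most $2^{16D\cdot2L/D}=N^{32}$ joint assignments. Each joint assignment induces a tuple on $e$. We put this tuple in $R_e$ if the following conditions hold.

- (a) If $e=e_{ij}$, then the tokens $(1,ij),\dots,(D,ij)$ concatenate to a pair in $T_{ij}$.
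- (b) For each $t$ with $r_t\in e$, there are strings $b_1,\dots,b_\kappa$ such that every token $(t,ij)$ has value $(b_i,b_j)$.

The legs of all tokens mentioned in these conditions meet $e$, so the conditions are well defined. The time bound follows from the bound $N^{32}$.

$(\Rightarrow)$ Given a solution $a_1,\dots,a_\kappa$, give every token its intended value. Then (a) and (b) hold everywhere.

$(\Leftarrow)$ Take a solution of the new instance. Consecutive vertices of a leg share an edge, so they give its token the same value. Thus each token has a single value. By (b), the tokens with first index $t$ determine segments $a_1[t],\dots,a_\kappa[t]$. By (a), the resulting strings satisfy every table.

For the labelled version, we include all tuples that satisfy (b). We label each with the conjunction of the circuits for the entries that (a) requires. ∎

*Proof of Theorem 7.* Given $\kappa$, search through $\mathcal H$ and through all candidate systems until a hypergraph with a $\binom\kappa2$-spider system is found. By Theorem 8 the search ends, and its running time depends only on $\kappa$. Proposition 11 then gives an fpt-reduction from 2-CSP.

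For membership, form a graph whose vertices are the tuples of the instance. Join two tuples if they belong to different edges and agree on their common variables. Solutions correspond to cliques of size $|E|$. ∎

The argument also applies to a single hypergraph $H$. An $O(\|I\|^q)$-time algorithm for instances on $H$, with $q\ge1$, gives an $O(N^{33q})$-time algorithm for $\kappa$-Clique on $N$-vertex graphs, where $\kappa=\Omega(\mathrm{subw}(H)^{1/4})$.

## 5 Completeness and Hardness for the $*$-$k$ and $k$-$*$ Hierarchies

We prove Theorem 5 in four propositions. In each hardness proof, the required member of the class is found by a search that depends only on the parameter.

**Proposition 12.** *If $\rho^*_H(F)$ and $\mathrm{subw}(H)$ are bounded on $\mathcal C$, then $\exists\forall\exists$-CSP($\mathcal C$) is para-NP-complete.*

*Proof.* Guess $\alpha$ and list $J_F$, using Theorem 4. For each $x\in J_F$, use Theorem 2 to decide whether $x$ extends to a solution of $I[\alpha]$. This only requires deleting tuples, so the hypergraph is unchanged. If $x$ extends, guess $\beta$ and check that $C(\alpha,x,\beta)=1$. This is a nondeterministic fpt-algorithm.

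For hardness, fix one member of $\mathcal C$ and an instance on it with exactly one solution. The question then includes satisfiability of an arbitrary circuit over $Z$. ∎

**Proposition 13.** *If $\rho^*_H(F)$ is bounded on $\mathcal C$, then $\exists\forall\exists$-CSP($\mathcal C$) is in $\exists^*\forall^k$-W[1].*

*Proof.* We first remove the inner quantifier. For each $x\in J_F$, add a copy $Z_x$ of $Z$ to $X$. Add a constraint on $F$ with tuples $J_F$, and label the tuple $x$ with $\neg C(X,x,Z_x)$. The answer is yes exactly when some assignment to the enlarged set $X$ leaves no solution.

Introduce an existential variable for every gate of every label. Let $\Theta$ be the usual 3CNF formula stating that these variables have the correct values. Let $w_\tau$ be the variable for the output of the label of the tuple $\tau$.

Introduce a universal variable $y_\tau$ for each tuple of each constraint, and let $k$ be the number of constraints. Let $\Delta$ be the disjunction of the following terms:

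- $y_\tau\wedge\neg w_\tau$, for every tuple $\tau$;
- $y_\tau\wedge y_{\tau'}$, for distinct tuples that belong to the same constraint or disagree on a common variable.

A weight-$k$ assignment falsifies $\Delta$ exactly when it selects the tuples of a solution. The circuit $\Theta\wedge\Delta$ has weft 1 and constant depth, so it gives the required instance. ∎

**Proposition 14.** *If $\mathrm{subw}(H)$ is unbounded on $\mathcal C$, then $\exists\forall\exists$-CSP($\mathcal C$) is $\exists^*\forall^k$-W[1]-hard, even with $C\equiv0$.*

*Proof.* Let $\psi(X,Y)$ be in 2DNF, with $Y=\{y_1,\dots,y_m\}$. We may assume $k\ge1$. The weight-$k$ assignments to $Y$ correspond to the sequences

$$0=p_0<p_1<\dots<p_k<p_{k+1}=m+1.$$

We construct a 2-CSP instance with $\kappa=k+1$, in which the string $a_i$ encodes the pair $(p_{i-1},p_i)$. This pair stands for a partial assignment. It makes $y_q$ false for $p_{i-1}<q<p_i$, and makes $y_{p_i}$ true if $p_i\le m$.

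That the strings describe such a sequence is a conjunction of conditions on at most two strings each. The entry $(a,b)$ of $T_{ij}$ is given by a circuit over $X$. It checks these conditions for positions $i$ and $j$. It also checks that no term of $\psi$ is made true by $X$ together with the partial assignments of $a$ and $b$.

Every term has at most two literals. So, under an assignment $\alpha$ to $X$, the solutions correspond exactly to the weight-$k$ assignments that falsify $\psi[\alpha]$. We apply Theorem 8 and the labelled version of Proposition 11, and set $C\equiv0$. The new instance is a yes-instance exactly when some $\alpha$ leaves no such assignment. ∎

The remaining case uses a construction that we need again in Section 6. Suppose that $\rho^*_H(F)\ge\kappa$. Take a rational fractional independent set $\mu$ with $\mu(F)\ge\kappa$, and let $D$ be a common denominator. Place tokens $(t,i)$, for $t\le D$ and $i\le\kappa$, on the vertices of $F$, with at most $D\mu(v)$ on each vertex $v$. The token $(t,i)$ holds the segment $a_i[t]$. The domain of a vertex consists of all assignments to its tokens.

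The assignments to all vertices now correspond bijectively to the sequences $a_1,\dots,a_\kappa\in\{0,1\}^L$. Every edge contains at most $D$ tokens, so the full relation on an edge has at most $N$ tuples. We call this *spreading $\kappa$ strings over $F$*.

**Proposition 15.** *If $\rho^*_H(F)$ is unbounded on $\mathcal C$, then $\exists\forall\exists$-CSP($\mathcal C$) is $\forall^k\exists^*$-hard, even with $X=\emptyset$.*

*Proof.* Let $\psi(Y,Z)$ and $k$ be given, with $|Y|=m$. Spread $k$ strings over $F$, where $L$ is the least multiple of $D$ with $2^L>m$. Give every edge the full relation, with all labels true.

The circuit $C$ reassembles the strings. It accepts if they are not $k$ distinct numbers between 1 and $m$. Otherwise it evaluates $\psi$ on $Z$ and on the weight-$k$ assignment that the strings describe. The two instances are equivalent. ∎

## 6 Additional Classifications

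The hardness results of Section 5 use arbitrary circuits in the existential parts. We now restrict the structure of the entire formula.

### 6.1 Restricting Both Quantifier Blocks

A *scheme* consists of disjoint sets $V$ and $Y$ of variables, a hypergraph $A$ on $V$, and a hypergraph $B$ with at least one edge. The vertex set of $B$ contains $Y$ and is contained in $V\cup Y$. Let $\mathcal S$ be a class of schemes.

> **$\forall\exists$-CSP($\mathcal S$)**
> *Instance:* A scheme in $\mathcal S$, a domain for each variable, an instance on $A$ (the *premise*) and an instance on $B$ (the *conclusion*).
> *Parameter:* $|V\cup Y|$.
> *Question:* Does every solution of the premise extend to $Y$ so as to satisfy the conclusion?

Divide the edges of $B$ into *parts*, the classes of the equivalence relation generated by sharing a vertex of $Y$. The *frontier* $F_p$ of a part $p$ is the set of vertices of $V$ that occur in its edges. Let $B|_Y$ consist of the nonempty sets $e\cap Y$, for $e\in B$. We use three measures:

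- the *universal width* $\mathrm{subw}(A)$;
- the *existential width* $\mathrm{subw}(B|_Y)$;
- the *cover number* $\max_p\rho^*_{A\cup B}(F_p)$.

**Theorem 16.** *The problem $\forall\exists$-CSP($\mathcal S$) is*

1. *in para-NP if universal width and cover number are bounded, and co-W[1]-hard otherwise;*
2. *in para-co-NP if existential width is bounded, and W[1]-hard otherwise;*
3. *fixed-parameter tractable if all three measures are bounded.*

*Proof. Membership.* Let $c$ bound the cover number, and let $n\ge2$ bound the number of tuples per relation. Let $\Pi_p$ be the projection of the solutions of the premise to $F_p$. In a yes-instance, every member of $\Pi_p$ extends to an assignment that satisfies all relations. So $|\Pi_p|\le n^c$ by Theorem 4.

If the universal width is bounded, we can list $\Pi_p$ with fpt delay. We fix the variables of $F_p$ one at a time, and use Theorem 2 to discard choices that do not extend. We reject if more than $n^c$ members appear.

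Distinct parts share no variable of $Y$. So it remains to check, for each $p$, that each member of $\Pi_p$ extends to satisfy the relations of $p$. For statement 1 we guess these extensions. For statement 3 we test for them using Theorem 2.

For statement 2, a no-instance is certified by a solution of the premise. Theorem 2, applied to $B|_Y$, verifies that this solution has no extension.

*Hardness from width.* Suppose the existential width is unbounded. Give the variables in $V$ singleton domains, and use the instance of Proposition 11 on $B|_Y$ as the conclusion. Give the edges contained in $V$ their full relations. This proves W[1]-hardness.

If the universal width is unbounded, use the instance of Proposition 11 as the premise, and make the relations of the conclusion empty. This proves co-W[1]-hardness.

*Hardness from cover number.* Given a 2-CSP instance, choose a scheme and a part $p$ with $\rho^*_{A\cup B}(F_p)\ge\kappa\ge2$. This part is not a single edge contained in $V$. Its existential variables therefore form a nonempty connected set, and each of its edges contains one of them.

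Spread $\kappa$ strings over $F_p$. Each existential variable of $p$ ranges over the quadruples $(i,j,a,b)$ with $i<j$ and $(a,b)\notin T_{ij}$. The relation on an edge of $p$ imposes two conditions. All its existential variables hold the same quadruple, and the tokens of strings $i$ and $j$ in this edge agree with $a$ and $b$. Such a relation has at most $\kappa^2N^3$ tuples. All other existential variables get singleton domains, and all other relations are full.

An assignment to $V$ extends exactly when its strings violate some table. So we have a yes-instance exactly when the 2-CSP instance has no solution. ∎

Under (H), the conditions in Theorem 16 are therefore necessary as well as sufficient for reductions to SAT, reductions to UNSAT, and fixed-parameter tractability, respectively.

### 6.2 Unbounded Alternation

A *quantified graph* $\Phi$ is a graph whose vertices are linearly ordered, with each vertex $v_i$ marked by a quantifier $Q_i$. Let $\mathcal Q$ be a class of quantified graphs.

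> **QCSP($\mathcal Q$)**
> *Instance:* A graph $\Phi\in\mathcal Q$ on $v_1,\dots,v_m$, a nonempty domain for each vertex, and a binary relation $R_{uv}$ for each edge $uv$.
> *Parameter:* $m$.
> *Question:* Is $Q_1v_1\cdots Q_mv_m\bigwedge_{uv}R_{uv}(u,v)$ true?

Chen and Dalmau [2] determined the fixed-parameter tractable cases. We determine the cases that reduce to SAT.

An atom whose later variable is universal amounts to a unary condition on its earlier variable. It can be removed in polynomial time, either by shrinking a domain or by deciding the condition outright. We ignore such edges from now on, and give them full relations in the hardness proof.

We push the quantifiers inward by processing the variables from last to first. We maintain a list of conjuncts, which is initially empty.

- At an existential variable $y$, collect the atoms whose later variable is $y$ and the conjuncts in which $y$ is free. Replace them by their conjunction, preceded by $\exists y$. Pull the leading existential quantifiers of the collected conjuncts into this new block.
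- At a universal variable $u$, put $\forall u$ in front of each conjunct in which $u$ is free. We regard these occurrences as separate copies of $u$.

Finally, merge the leading existential blocks of the remaining conjuncts. Each step preserves equivalence. The result is a tree of formulas

$$\psi_t=\forall U_t\,\exists Y_t\ \Big(\text{atoms of }t\ \wedge\bigwedge_{c\text{ a child of }t}\psi_c\Big),$$

where $U_t$ is empty at the root and nonempty elsewhere. We call the atoms of $t$ and the formulas $\psi_c$ the *conjuncts at $t$*.

Let $F_t$ consist of $U_t$ and the free variables of $\psi_t$. Let $K_t$ be the set of existential variables bound anywhere in $\psi_t$. For every node $t$ other than the root, induction over the construction gives two properties. The set $K_t$ is connected by atoms of $\psi_t$, and every variable in $F_t$ is joined to $K_t$ by an atom of $\psi_t$.

We define a digraph on the variables. For each node $t$, there is an arc from $v$ to $y\in Y_t$ whenever $v$ and $y$ are distinct free variables of the same conjunct at $t$. The *dependency number* of $\Phi$ is the maximum, over all $t$, of the number of vertex-disjoint directed paths from universal variables to $F_t$. Single-vertex paths count. All variables on such paths lie in $U_t$ or are bound above $t$.

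For example, take the prefix $\forall u_1\exists Y_1\cdots\forall u_q\exists Y_q$, where each $Y_i$ is a clique of size $q$ joined to $u_i$. If $Y_i$ is joined to just one vertex of $Y_{i-1}$, the dependency number is at most 2. If it is joined to all of $Y_{i-1}$, the dependency number is $q$.

**Theorem 17.** *If $\mathcal Q$ has bounded dependency number, then* QCSP($\mathcal Q$) *is in para-NP. Otherwise it is co-W[1]-hard.*

We prove the two halves separately.

**Proposition 18.** *If the dependency number is at most $w$ on $\mathcal Q$, then* QCSP($\mathcal Q$) *is in para-NP.*

*Proof.* Let $n$ bound the domain sizes. A certificate lists, for each node $t$, at most $n^w$ assignments to $F_t$, each with an extension to $Y_t$. The list at the root must be nonempty.

For each entry, we check the atoms of $t$. We also check that, for each child $c$ and each assignment to $U_c$, the resulting assignment to $F_c$ is listed at $c$. Since $|U_c|\le w$, this takes fpt-time. By induction from the leaves, an accepted certificate proves the sentence.

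Conversely, suppose the sentence is true. A *play* descends the tree with arbitrary values for the universal variables. At each node $a$, it uses the lexicographically least assignment to $Y_a$ that makes all conjuncts at $a$ true. It suffices to show that plays produce at most $n^w$ assignments to $F_t$.

By Menger's theorem, some set $S$ of at most $w$ variables meets all directed paths from universal variables to $F_t$. We may assume that each variable in $S$ lies on such a path. Let $R$ consist of the variables that have a directed path to $F_t$ avoiding $S$. Then $R$ contains no universal variable, $F_t\subseteq R\cup S$, and all arcs into $R$ start in $R\cup S$.

Take two plays down to $t$ that agree on $S$. We show, by induction from the root, that they agree on $R$. At a node $a$, consider the conjuncts that contain a variable of $R\cap Y_a$. All their free variables lie in $R\cup S$, so those outside $R\cap Y_a$ have the same values in both plays. In each play, the assignment to $R\cap Y_a$ is the least one that satisfies these conjuncts. Indeed, a smaller one could be substituted to give a smaller valid assignment to $Y_a$. So the plays agree on $R\cap Y_a$.

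Thus the values on $S$ determine those on $F_t$, which gives the bound $n^w$. ∎

**Proposition 19.** *If the dependency number is unbounded on $\mathcal Q$, then* QCSP($\mathcal Q$) *is co-W[1]-hard.*

*Proof.* Given a 2-CSP instance, choose $\Phi\in\mathcal Q$, a node $t$, and disjoint paths $P_1,\dots,P_\kappa$ from universal variables to $F_t$. For each node $c$ other than the root, fix a variable $u_c\in U_c$. The value of a variable has the following components.

- Every variable holds a *string* in $\{0,1\}^L$.
- Every universal variable also holds an *index* in $\{1,\dots,L\}$.
- For each non-root node $c$, every variable in $K_c$ holds a *$c$-probe* $(p,\beta)\in\{1,\dots,L\}\times\{0,1\}^\kappa$.
- Every variable in $K_t$ holds a quadruple $(i,j,a,b)$, with $i<j$ and $a,b\in\{0,1\}^L$.

Since $(\log N)^m\le g(m)N$ for a computable $g$, the domains have size $f(\kappa)N^{O(1)}$. The relations impose three kinds of condition.

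- (a) On an atom whose two variables lie on the same path $P_i$, their strings are equal.
- (b) On an atom of $\psi_c$ inside $K_c$, the $c$-probes are equal. On an atom between $u_c$ and $K_c$, the position $p$ of the $c$-probe equals the index of $u_c$. On an atom between $K_c$ and a free variable $v$ of $\psi_c$ lying on $P_i$, the bit $\beta_i$ equals bit $p$ of the string of $v$.
- (c) On every atom of $\psi_t$, the variables in $K_t$ hold a common quadruple with $(a,b)\notin T_{ij}$. If the atom contains the last vertex of $P_i$, that vertex has string $a$. If it contains the last vertex of $P_j$, that vertex has string $b$.

Each edge occurs as exactly one atom, and all copies of a universal variable have the same domain. So this defines an instance on $\Phi$. We claim that the 2-CSP instance has no solution if and only if the sentence is true.

$(\Rightarrow)$ Let $a_i$ be the string chosen for the first vertex of $P_i$. The existential player copies $a_i$ to the rest of $P_i$, which is possible because arcs never lead upward in the tree.

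In a $c$-probe, the player takes $p$ to be the index of $u_c$. The bit $\beta_i$ is bit $p$ of $a_i$ if the first vertex of $P_i$ is bound above $c$, and is 0 otherwise. All the strings $a_i$ are known when $Y_t$ is reached, and they violate some table. The player puts one such violation in all the quadruples. Conditions (a)–(c) then hold.

$(\Leftarrow)$ Suppose that the sentence is true and that $a_1,\dots,a_\kappa$ is a solution. Descend to $t$, giving the string $a_i$ to the first vertex of $P_i$, and choosing existential values that keep all conjuncts true.

Whenever a conjunct $\psi_c$ is true, all its atoms can be satisfied simultaneously, with any prescribed index $p$ for $u_c$. The set $K_c$ is connected, so all $c$-probes coincide. By (b), any two free variables of $\psi_c$ on the same path agree in bit $p$. As $p$ was arbitrary, their strings are equal.

Together with (a), this shows that each arc of $P_i$ preserves the string. So the last vertex of $P_i$ holds $a_i$. The atoms of $\psi_t$ can also be satisfied with these values. By (c) and the connectivity of $K_t$, we get $(a_i,a_j)\notin T_{ij}$ for some $i<j$, a contradiction. ∎

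## 7 Conclusion

We determined the structural restrictions under which several general forms of quantified constraint satisfaction admit fpt-reductions to SAT. With one universal block, two measures decide the matter: submodular width and fractional edge cover number. Their failure leads to the two hierarchies of de Haan and Szeider. With binary constraints and unbounded alternation, the deciding measure is the number of disjoint dependency paths. The routing theorem behind the first result also restores Marx's classification of constraint satisfaction, now under FPT ≠ W[1].

The hardness and completeness statements are unconditional. The resulting non-existence of reductions depends on (H), which we do not prove, and which would imply NP ≠ co-NP. We have not settled whether the $*$-$k$ hierarchy is strict.

Two classification problems remain open. One is to combine unbounded arity with unbounded alternation. The other is to extend Theorem 16 to fpt-algorithms that make many calls to a SAT solver.
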